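# Universal point sets for planar graphs have size $n\,2^{\Theta(\sqrt{\log n})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a point set on which every $n$-vertex planar graph has a crossing-free straight-line drawing must have at least $n\,2^{\Omega(\sqrt{\log n})}$ points. The best previous lower bound was $(1.293-o(1))n$. Thus universal point sets of size $O(n)$, or even $n\log^{O(1)}n$, do not exist. The bound holds already for planar 3-trees, and it matches Gordon's recent upper bound up to the constant in the exponent.

## 1. Introduction

A finite set $P\subset\mathbb R^2$ is *universal* for a class of graphs if every graph in the class has a crossing-free straight-line drawing with its vertices at distinct points of $P$. Let $f(n)$ be the minimum size of a universal set for the $n$-vertex planar graphs. Whether $f(n)=O(n)$ is a long-standing question, attributed to Mohar and listed as Problem 45 of The Open Problems Project [6]. Logarithms are in base 2.

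**Known upper bounds.** Grid drawings give $f(n)=O(n^2)$ [8, 14]. Bannister, Cheng, Devanny and Eppstein [2] obtained $n^2/4-\Theta(n)$ using superpatterns. In 2026, Gordon [10] proved $f(n)\le n\,2^{O(\sqrt{\log n})}$ and left open whether $f(n)=O(n)$.

Several subclasses have also been studied. Fulek and Tóth [9] had earlier obtained $O(n^{3/2}\log n)$ for planar 3-trees. Felsner et al. [7] obtained $2n-2$ for bipartite planar graphs and for subcubic planar graphs. Angelini, Bruckdorfer, Kaufmann and Mchedlidze [1] obtained $O(n\log n)$ for 2-outerplanar graphs, and proposed $d$-outerplanar graphs as a route to the general problem.

**Known lower bounds.** All previous lower bounds are linear. After work of Chrobak and Karloff [4] and Kurowski [12], the best is $(1.293-o(1))n$, due to Scheucher, Schrezenmaier and Steiner [13].

**Theorem 1.** *There is an absolute constant $\alpha>0$ such that the following holds for all sufficiently large $n$.*

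*(a) Every universal point set for the $n$-vertex planar 3-trees has at least $n\,2^{\alpha\sqrt{\log n}}$ points.*

*(b) For every $d\ge3$, every universal point set for the $d$-outerplanar $n$-vertex planar 3-trees has at least $\alpha n\,2^{\alpha\min\{d,\sqrt{\log n}\}}$ points.*

**Corollary 2.** *We have $f(n)=n\,2^{\Theta(\sqrt{\log n})}$. The minimum length of a permutation containing all 213-avoiding permutations of length $n$ is also $n\,2^{\Theta(\sqrt{\log n})}$.*

Indeed, Gordon [10] proves both upper bounds, and such a permutation of length $M$ gives $f(n+3)\le M+3$ by [2]. The previous lower bound for the permutation problem was $\Omega(n\log n)$ [2].

**Outline.** Given $P$, we build a gadget whose faces demand prescribed numbers of points of $P$. Every drawing that meets the demands encloses $1+\varepsilon$ times the total demand, for an absolute constant $\varepsilon>0$. The gadget has $2^{O(J)}$ demanding faces, and its own vertices number only a $2^{-\Omega(J)}$ fraction of the demand. Nesting gadgets $J$ times gives a graph of size $2^{O(J^2)}$ that wastes a factor $2^{\Omega(J)}$.

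The gadget has two ingredients.

- A dimension count forces many edges to have either wasted points beside them or few points "along" them (Section 3).
- We replace these edges by paths whose demands oscillate at a random subset of $J$ scales. Paths for different subsets share few points, so a small set cannot accommodate most of them (Sections 4 and 5).

The proof of Theorem 1 is self-contained. The sampling in Lemma 3 follows the method of Clarkson and Shor [5]. Lemma 5 is a dyadic form of Jones's flatness estimate [11]. The idea that sequences oscillating at different scales are hard to align appears in work on common subsequences, such as that of Bukh and Ma [3].

## 2. Preliminaries

Throughout, $P$ has no three collinear points. This loses no generality, since a small perturbation preserves any finite collection of crossing-free drawings. For a region $R$, write $\#R=|P\cap R|$. Triangles and faces are open regions.

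A *stacked triangulation* (a plane 3-tree) is obtained from an *outer triangle* by repeatedly inserting a vertex into an inner face and joining it to the three corners. All drawings are crossing-free, straight-line, and have their vertices in $P$. A triangulation has the same facial triangles in every drawing. A drawing is *proper* if the outer triangle bounds the unbounded face. The inner faces then tile the outer triangle.

We will give inner faces nonnegative *weights*, which are zero unless specified. A proper drawing is *feasible* if every inner face contains at least as many points of $P$ as its weight.

### Coordinates relative to a base

Fix a *base*: two points $b,c\in P$ and an open side of the line $bc$. Choose affine coordinates with $b=(0,0)$, $c=(1,0)$, and chosen side $Y>0$. Give a point $p=(X,Y)$ on this side the new coordinates
$$(p_1,p_2)=\Big(\frac{X-1}{Y},\,-\frac XY\Big).$$
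This map is projective, so it preserves segments. Words such as "left" and "higher" refer to the new coordinates. Rays from $b$ become horizontal and rays from $c$ become vertical. Consequently:

- No two points of $P$ share a coordinate.
- The triangle $bpq$ consists of the points horizontally to the left of the segment $pq$. The triangle $cpq$ consists of the points vertically below it.
- A point $p$ lies in the triangle $qbc$ if and only if $p_1<q_1$ and $p_2<q_2$. We write this as $p\prec q$, and put $D(q)=\{p:p\prec q\}$.

For $p\prec q$ define
$$\operatorname{band}(p,q)=D(q)\setminus\overline{D(p)},\qquad \operatorname{box}(p,q)=\{z:p\prec z\prec q\}.$$
Each point of $P$ in the band lies in exactly one of three regions: the box, the *left arm* $\{z_1<p_1,\ p_2<z_2<q_2\}$, and the *bottom arm* $\{p_1<z_1<q_1,\ z_2<p_2\}$.

### Fans and slots

A *fan* with base $bc$ consists of an edge $bc$ and a path $p_0\dots p_r$ all of whose vertices are joined to $b$ and $c$. Its outer triangle is $p_rbc$. It is a stacked triangulation, and $p_0\prec\dots\prec p_r$ in every proper drawing.

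A *slot* of a stacked triangulation is an edge $pq$ with incident inner faces $bpq$ and $cpq$, where $bc$ is an edge and $p$ lies inside the triangle $qbc$. In a proper drawing, the band and box of the slot are $\operatorname{band}(p,q)$ and $\operatorname{box}(p,q)$, taken relative to the slot's own base $bc$.

To *subdivide* a slot, replace $pq$ by a path and join the new vertices to $b$ and $c$. The result is again stacked: in place of inserting $p$ into $qbc$, insert the path vertices one at a time. In a proper drawing the path is a $\prec$-chain, and the new faces tile the band. Deleting the new vertices and restoring the segment $pq$ gives a proper drawing of the original graph.

## 3. The skeleton

A *module* is built from a fan with base $bc$ and path
$$v_0^-,\ v_0^+,\ w_1,\ v_1^-,\ v_1^+,\ w_2,\ v_2^-,\ v_2^+ .$$
The three edges $v_i^-v_i^+$ are *designated slots*, called *joints*. Each of the other four path edges has the form $vw$, where $w\in\{w_1,w_2\}$. For each such edge and each $o\in\{b,c\}$, insert a vertex $v^*$ into the face $vwo$. The edge $v^*v$ is a designated slot with base $wo$, and the face $v^*wo$ is called a *pocket*.

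A module thus has 11 designated slots, 8 pockets, and 16 vertices besides $b$ and $c$. In a proper drawing, the slot bands and pockets are pairwise disjoint. They lie in $\operatorname{band}(v_0^-,v_2^+)$, which we call the band of the module.

Let $0<\theta<1$, and let $s\ge1$ and $u\ge2$ be integers. For $m\in\{1,\dots,s\}^8$, a proper drawing of the module is *$m$-tight* if

- the $r$-th pocket contains between $m_ru$ and $(m_r+1)u$ points of $P$, for each $r$, and
- every designated slot has $\#\mathrm{band}\le2u$ and $\#\mathrm{box}\ge\theta u$.

The next lemma says that tight drawings have only seven degrees of freedom with which to meet eight demands.

**Lemma 3.** *Fix a base $bc$ and a set $Q\subseteq P$ on its chosen side, with $|Q|\le80su$. Call $m$ realizable in $Q$ if there is an $m$-tight drawing on this base whose band meets $P$ only in points of $Q$. Then $O(\theta^{-11}s^7)$ vectors are realizable in $Q$, with an absolute implied constant.*

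*Proof.* Fix one drawing for each realizable $m$. Form $S\subseteq Q$ by including each point independently with probability $1/u$. Say that $S$ *catches* $m$ if it contains no vertex of the drawing, and the band of each designated slot contains exactly one point of $S$, which lies in the slot's box. Since $(1-1/u)^{2u}\ge1/16$, this has probability at least $2^{-16}(\theta/16)^{11}$.

We show that any fixed $S$ catches $O(|S|^3s^4)$ vectors. Since $\mathbb E|S|^3=O(s^3)$, the lemma follows. All coordinates below are relative to $bc$.

Consider a caught drawing. Let $x_i$ be the sample point in the box of the joint $v_i^-v_i^+$. Then
$$S\cap D(x_i)=S\cap D(v_i^-),\qquad S\cap D(v_i^+)=\{x_i\}\cup\big(S\cap D(x_i)\big).\tag{1}$$

Now let $vw$ be one of the other four path edges. Its *tips* are the sample points $y$ and $z$ in the boxes of the slots inside $vwb$ and $vwc$, respectively. By the definition of a box, the pocket inside $vwb$ lies in the triangle $ywb$. Hence all other sample points in $vwb$ are horizontally left of the segment $yw$. Likewise, all other sample points in $vwc$ are vertically below the segment $zw$.

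*Step 1: the edge below a joint.* Let $vw=v_i^-w_i$, so $w\prec v$. The tip $y$ is higher than $w$ and than all other sample points in $vwb$. Every sample point in $vwc$ other than $z$ is lower than $z$ or lower than $w$. By (1), the highest point of $S\cap D(x_i)$ is therefore a tip of this edge. *Select* this tip. It is determined by $S$ and $x_i$.

*Step 2: the edge above a joint.* Let $vw=v_i^+w_{i+1}$ and $x=x_i$, so $x\prec v\prec w$. Now $y$ is the lowest sample point in $vwb$, and $z$ is the leftmost sample point in $vwc$. The line $vw$ has positive slope, with $y$ above it and $z$ below it. So $y_1<z_1$ or $z_2<y_2$.

Suppose $y_1<z_1$, and select $y$. Both $x$ and $y$ are left of $z$. Consider any $p\in S$ that is lower than $y$ and left of at least one of $x,y$. It lies in $D(w)$, but in neither $vwb$ nor $vwc$. So $p\in D(v)$, and (1) gives $p=x$ or $p\prec x$. There are two cases.

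- If $y$ is left of $x$, then $y$ is the lowest sample point that is above and left of $x$. So $x$ determines $y$.
- If $y$ is right of $x$, then $x$ is the greatest element of $S\cap D(y)$ under $\prec$. So $y$ determines $x$.

Otherwise $z_2<y_2$, and we select $z$ and argue symmetrically. In all, the pair consisting of $x$ and the selected tip has $O(|S|)$ possible values.

By Steps 1 and 2, there are $O(|S|^3)$ possibilities for $x_0,x_1,x_2$ together with the four selected tips. Fix one.

*Step 3: the four pockets at $w=w_i$.* Let $\tau,\tau'$ be the selected tips of the two path edges at $w$. Put $R=P\cap\operatorname{band}(x_{i-1},x_i)$. This set is now fixed, and $R\subseteq Q$.

Work in the original plane. The rays from $w$ through $b,\tau,c,\tau'$ occur in this cyclic order. Each of the four sectors they bound contains one of the four pockets at $w$. The set $R$ consists of the points in these pockets, some points from six slot bands, and at most seven vertices. Hence the number of points of $R$ in a sector is $(m_r+O(1))u$, where $r$ indexes its pocket.

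For each $o\in\{b,c,\tau,\tau'\}$, draw $O(s)$ lines through $o$ that avoid $P\setminus\{o\}$, so that each open double wedge between consecutive lines contains at most $u$ points of $R$. Add the six lines spanned by $b,c,\tau,\tau'$. This arrangement does not depend on $w$. It has $O(s^2)$ open cells, and $w$ lies in one of them.

Move $w$ along a segment within a cell. The four rays keep their cyclic order, and the ray through $o$ stays in one double wedge at $o$. So only $O(u)$ points of $R$ change sector. Each cell is therefore compatible with only $O(1)$ values of the four parameters $m_r$.

Applying this to $w_1$ and $w_2$ leaves $O(s^4)$ possible vectors $m$, as required. ∎

The *skeleton* consists of $k$ modules on a common base $bc$, the last path vertex of each being the first path vertex of the next. It is a stacked triangulation with $15k$ inner vertices.

**Proposition 4.** *For every $\theta\in(0,1)$ there is an integer $s\ge12$ with the following property. For every $P$ and all integers $u\ge2$ and $k>\log|P|$, the pockets of the skeleton can be given weights in $\{u,2u,\dots,su\}$ so that the following holds.*

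*Let $W$ be $11ku$ plus the total pocket weight. If in a feasible drawing every designated slot satisfies*
$$\#\mathrm{band}\ge u\qquad\text{and}\qquad(\#\mathrm{band}-u)+\#\mathrm{box}\ge2\theta u,\tag{2}$$
*then the outer triangle contains at least $W+\theta uk/2$ points of $P$.*

*Proof.* Choose $s\ge12$ so that the bound in Lemma 3 is at most $2^{-100}s^8$. Give the pockets of module $i$ the weights $u\,m^{(i)}$, where the vectors $m^{(i)}\in\{1,\dots,s\}^8$ are independent and uniform.

Suppose a feasible drawing satisfies (2), but its outer triangle $abc$ contains fewer than $W+\theta uk/2$ points. Note that $W+\theta uk/2\le9suk$. The band of each module contains at least $11u$ points more than the module's total pocket weight. These bands are disjoint, so more than $k/2$ modules exceed this minimum by less than $\theta u$. By (2), each such module $i$ is $m^{(i)}$-tight.

For each possible triangle $abc$ with at most $9suk$ points, fix a partition of $D(a)$ into $9k$ vertical strips and a partition into $9k$ horizontal strips, each strip containing at most $su$ points of $P$. Let $p_0\prec\dots\prec p_k=a$ be the end vertices of the modules. The *record* of the drawing lists the two strips containing each $p_i$, with $a$ assigned to the last strips. By monotonicity there are at most $\binom{10k}{k}^2\le2^{20k}$ records.

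Let $Q_i$ consist of the points of $P$ in the vertical strips from that of $p_{i-1}$ to that of $p_i$, together with those in the corresponding horizontal strips. It depends only on $abc$ and the record, and it contains all points of $P$ in the band of module $i$. Also $\sum_i|Q_i|\le20ksu$, so at most $k/4$ of these sets have more than $80su$ points.

Hence for at least $k/4$ indices $i$, we have $|Q_i|\le80su$ and $m^{(i)}$ is realizable in $Q_i$. For a fixed triangle and record these events are independent, and each has probability at most $2^{-100}$. The probability that any violating drawing exists is thus at most
$$|P|^3\cdot2^{20k}\cdot2^k\cdot2^{-25k}<1.\qquad∎$$

## 4. Curves that oscillate at different scales

Fix the following absolute constants. Let $B=2^{11}$ and $L=B/2$. Define $\eta\in(0,1)$ by $2^{-2\eta}=(1-1/B)^{1/10}$. Choose $\gamma>0$ with
$$3\sqrt\gamma+60(100L)^2\gamma\le1/100,\tag{3}$$
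and put $\kappa=\gamma^{3/2}$.

Let $J$ be a sufficiently large integer, and put
$$K=B^{2J},\qquad \ell_j=K/B^j,\qquad \sigma=\gamma/\sqrt J.$$
In particular we may assume $\sigma\ell_J\ge400$. For a *word* $\omega\in\{0,1\}^J$, define on $[0,K]$
$$F_\omega(t)=\sigma\sum_{j=1}^J\omega_jT_j(t),\qquad\text{where } T_j(t)=\operatorname{dist}(t,\ell_j\mathbb Z).$$
The derivatives $T_j'$ take the values $\pm1$ and are pairwise orthogonal. Therefore
$$\int_0^K(F_\omega')^2\le\gamma^2K.\tag{4}$$

A *tracing* of $\omega$ is a continuous map $\Gamma=(X,Y):[0,K]\to\mathbb R^2$, affine between consecutive integers, such that $|Y'|\le X'$ and the error $E(t)=\Gamma(t)-(t,F_\omega(t))$ satisfies
$$\int_0^K|E'|\le3\gamma^2K.$$
Norms are Euclidean.

*Dyadic intervals* are obtained from $[0,K]$ by repeated halving, down to length 1. The *chord* of a function on an interval is the affine function agreeing with it at the endpoints. For a given tracing, let $\Delta(I)$ be the maximum distance on $I$ between $E$ and its chord. Call a dyadic interval $I$ *calm* if $\int_{I'}|E'|\le\kappa|I'|$ for every dyadic $I'\supseteq I$. By (3), $[0,K]$ is calm.

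**Lemma 5.** *For every tracing, $\displaystyle\sum_{I\text{ calm}}\Delta(I)^2/|I|\le60\kappa^2K$.*

*Proof.* Consider the tree with root $[0,K]$ in which each calm interval $I$ of length greater than 1 has its halves $I_1,I_2$ as children. Its leaves partition $[0,K]$, and every node satisfies $\int_I|E'|\le2\kappa|I|$.

For a leaf, put $\mu(I)=\Delta(I)$, which is at most $2\kappa|I|$. For an internal node, let $\mu(I)$ be the distance between $E$ and its chord at the midpoint of $I$. Put $e([t,t'])=|E(t')-E(t)|^2/(t'-t)$. The parallelogram law gives
$$e(I_1)+e(I_2)-e(I)=4\mu(I)^2/|I|.$$
Since $e(I)\le4\kappa^2|I|$ at the leaves, telescoping shows that the internal nodes contribute at most $\kappa^2K$ to $\sum\mu(I)^2/|I|$. The leaves contribute at most $4\kappa^2K$.

At an internal node, $\Delta(I)\le\mu(I)+\max\{\Delta(I_1),\Delta(I_2)\}$. Using $(x+y)^2\le3x^2+\frac32y^2$, we get
$$\frac{\Delta(I)^2}{|I|}\le3\frac{\mu(I)^2}{|I|}+\frac34\left(\frac{\Delta(I_1)^2}{|I_1|}+\frac{\Delta(I_2)^2}{|I_2|}\right).$$
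So the sum $\Sigma$ of $\Delta(I)^2/|I|$ over the whole tree satisfies $\Sigma\le15\kappa^2K+\frac34\Sigma$. ∎

**Lemma 6.** *Every tracing $\Gamma$ has a set of at least $K/2$ good times in $\{1,\dots,K\}$ such that the following hold.*

*(i) If $t$ is good, then $|\Gamma(t)-\Gamma(t-1)|\le2$.*

*(ii) Let $\Gamma,\tilde\Gamma$ be tracings of $\omega,\tilde\omega$, where $\omega_j=1$ and $\tilde\omega_j=0$ for at least $J/5$ indices $j$. Call a good time $t$ of $\Gamma$ a meeting time if $|\Gamma(t)-\tilde\Gamma(\tilde t)|\le4$ for some good time $\tilde t$ of $\tilde\Gamma$. Then there are at most $2^{-2\eta J}K$ meeting times.*

*Proof.* For $1\le j\le J$, let $I_j(t)$ be the dyadic interval of length $L\ell_j$ containing $[t-1,t]$. Call the pair $(t,j)$ *clean* if

1. $[t-1,t]$ is calm,
2. $\Delta(I_j(t))\le\sigma\ell_j/100$, and
3. $t$ is at distance at least $5\ell_j$ from both ends of $I_j(t)$.

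The maximal dyadic intervals with $\int_I|E'|>\kappa|I|$ have total length at most $3\sqrt\gamma K$. So condition 1 fails for at most a $3\sqrt\gamma$ fraction of the $JK$ pairs.

If condition 1 holds and condition 2 fails, then $I=I_j(t)$ is calm and $\Delta(I)>\sigma|I|/(100L)$. By Lemma 5, such intervals have total length at most
$$60\kappa^2K(100L/\sigma)^2=60(100L)^2\gamma JK.$$

Condition 3 fails for at most a $10/L<1/100$ fraction of the pairs. By (3), at most $1/50$ of all pairs are not clean.

Call $t$ *good* if $(t,j)$ is clean for all but at most $J/20$ indices $j$. By Markov's inequality, at least $K/2$ times are good. If $t$ is good, then $[t-1,t]$ is calm, so $|\Gamma(t)-\Gamma(t-1)|\le\sqrt2(1+\kappa)\le2$. This proves (i).

For (ii), consider the $B$-ary tree of depth $2J$ whose nodes at depth $j$ are the dyadic intervals of length $\ell_j$. Identify time $t$ with the leaf $[t-1,t]$. Let $t$ be a meeting time, with partner $\tilde t$. For at least $J/10$ indices $j$ we have $\omega_j=1$ and $\tilde\omega_j=0$, with $(t,j)$ clean for $\Gamma$ and $(\tilde t,j)$ clean for $\tilde\Gamma$.

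*Claim. For each such $j$, the ancestor $I$ of $t$ at depth $j$ has a child containing no meeting time.*

Write $\ell=\ell_j$ and $\tilde I=I_j(\tilde t)$. On a dyadic interval of length $L\ell=\ell_{j-1}/2$, the functions $T_i$ with $i<j$ are affine. Those with $i>j$ vanish at the endpoints and have sum at most $\ell/100$. Condition 2 therefore gives two facts:

- On $\tilde I$, the curve $\tilde\Gamma$ is within $\sigma\ell/50$ of its chord.
- On $I$, the curve $\Gamma-(0,\sigma T_j)$ is within $\sigma\ell/50$ of an affine map.

The chord of $\tilde\Gamma$ on $\tilde I$ has horizontal speed at least $1-\kappa$, and it lies on a line of slope $a\in[-1,1]$. Write this line as $\psi=0$, where $\psi(x,y)=y-ax-a_0$. The function $\psi$ is $\sqrt2$-Lipschitz.

Let $r$ be any meeting time in $I$, with partner $\tilde r$. Since $I$ is calm,
$$|\tilde X(\tilde r)-\tilde X(\tilde t)|\le8+(1+\kappa)\ell<4\ell.$$
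By condition 3, the values of $\tilde X$ at both ends of $\tilde I$ differ from $\tilde X(\tilde t)$ by at least $5\ell(1-\kappa)-\sigma\ell/50\ge4\ell$. Since $\tilde X$ is monotone, $\tilde r\in\tilde I$. The first fact now gives $|\psi(\Gamma(r))|\le\sqrt2(\sigma\ell/50+4)$.

Combining this with the second fact, we find an affine function $\chi$ such that
$$|T_j(r)-\chi(r)|\le\sqrt2\,(\ell/25+4/\sigma)\le\ell/10$$
for every meeting time $r$ in $I$.

Suppose that the first, the $(B/2)$-th and the last child of $I$ contain meeting times $r_1<r_2<r_3$. Then $\chi(r_1)$ and $\chi(r_3)$ are at most $\ell/B+\ell/10$, whereas $\chi(r_2)\ge\ell/2-\ell/B-\ell/10$. This is impossible for an affine function, and the claim follows.

Finally, if meeting times exist, walk down from the root, choosing uniformly among the children that contain a meeting time. By the claim, each meeting time is reached with probability at least $K^{-1}(B/(B-1))^{J/10}$. So there are at most $(1-1/B)^{J/10}K=2^{-2\eta J}K$ of them. ∎

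## 5. Subdividing a slot

We now enforce condition (2) using few vertices. Put $\theta=\gamma^2/4$.

**Proposition 7.** *Let $J$ be sufficiently large, let $|P|\le2^{J^3}$, and let $g$ be a positive integer. Put*
$$k=J^4,\qquad u=kKg,\qquad h=\lceil2^{-\eta J}g\rceil.$$
*Subdivide a slot into $kK(h+1)$ edges. The new faces can be given weights with sum $u$, at most $2kK$ of them positive, so that (2) holds in every feasible drawing on $P$.*

*Proof.* Let the slot be $pq$, with base $bc$. Divide the path, starting from $p$, into $k$ *blocks* of $K$ *steps*. Each step has $h+1$ edges and $h$ interior vertices.

Choose an independent uniform word $\omega$ for each block. Let $\phi_t=F_\omega(t)-F_\omega(t-1)$, and let $\bar\phi_t$ be the point of $[-1,1]$ nearest to $\phi_t$. In step $t$ of the block, give the two faces on the first edge the weights
$$g(1+\bar\phi_t)/2\ \text{ (the face containing }b),\qquad g(1-\bar\phi_t)/2\ \text{ (the face containing }c).$$
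The total weight is $u$, so $\#\mathrm{band}\ge u$ in every feasible drawing. By (4),
$$\sum_t|\phi_t-\bar\phi_t|\le\sum_t\phi_t^2\le\gamma^2K.\tag{5}$$

Fix positions of $b,c,p,q$ in $P$ for which $\#\mathrm{band}\ge u$ but the second inequality of (2) fails. We show that they extend to a feasible drawing with probability at most $2^{-k}$. This suffices, because $|P|^42^{-k}<1$.

Let $Q=P\cap\operatorname{box}(p,q)$, so that $|Q|\le u$. For a point $z$, let $U(z)$ count the points of $P$ in the left arm that are lower than $z$. Let $V(z)$ count the points of $P$ in the bottom arm that are left of $z$. Put
$$\Phi=(U+V,\ U-V)/g.$$
Call a word $\omega$ *supported* if there are a tracing $\Gamma$ of $\omega$ and disjoint $h$-element sets $Q_1,\dots,Q_K\subseteq Q$ with
$$|\Phi(z)-\Gamma(t)|\le|\Gamma(t)-\Gamma(t-1)|\qquad\text{for all $t$ and all } z\in Q_t.\tag{6}$$
This property depends only on $\omega$ and the four fixed points.

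*A feasible drawing makes at least $k/2$ of the chosen words supported.* The weighted face containing $b$ in a step lies between the heights of the step's endpoints. Its points of $P$ belong to the left arm or to $Q$. So the increase of $U$ over the step is at least the weight of that face minus the number of points of $Q$ in it. The same holds for $V$ and the face containing $c$.

Consider the $2kK$ differences "increase minus weight". Their sum is $\#\mathrm{band}-|Q|-u$, and their negative parts total at most $|Q|$. Their absolute values therefore sum to at most
$$\#\mathrm{band}-u+|Q|<2\theta u=\gamma^2kKg/2.$$
So in at least $k/2$ blocks, the absolute values sum to at most $\gamma^2Kg$.

In such a block, let $\Gamma(0),\dots,\Gamma(K)$ be the images under $\Phi$ of the endpoints of the steps, and interpolate linearly. Both $U$ and $V$ are nondecreasing along the path, so $|Y'|\le X'$. By (5),
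$$\int_0^K|E'|\le\sqrt2\,\gamma^2K+\gamma^2K\le3\gamma^2K.$$
Thus $\Gamma$ is a tracing of the block's word. Let $Q_t$ be the set of interior vertices of step $t$. Monotonicity of $U$ and $V$ gives (6), so the word is supported.

*A random word is rarely supported.* Let $\pi$ be the probability that a uniform word is supported. For each supported $\omega$, fix a tracing and sets $Q_t$ as in (6), and let $Z_\omega$ be the union of the $Q_t$ over the good times $t$. Then $hK/2\le|Z_\omega|\le hK$. For unsupported words put $Z_\omega=\emptyset$.

Let $\omega,\tilde\omega$ be independent and uniform. By Hoeffding's inequality, they satisfy the hypothesis of Lemma 6(ii) except with probability at most $e^{-J/200}\le2^{-2\eta J}$. By (6) and Lemma 6(i), every point of $Z_\omega\cap Z_{\tilde\omega}$ lies in $Q_t$ for some meeting time $t$. Hence
$$\mathbb E|Z_\omega\cap Z_{\tilde\omega}|\le2hK\,2^{-2\eta J}.$$
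By the Cauchy–Schwarz inequality,
$$\Big(\frac{\pi hK}{2}\Big)^2\le\Big(\sum_{z\in Q}\Pr[z\in Z_\omega]\Big)^2\le|Q|\cdot\mathbb E|Z_\omega\cap Z_{\tilde\omega}|\le kKg\cdot2hK\,2^{-2\eta J}.$$
Thus $\pi^2\le8J^42^{-\eta J}$, and $\pi\le1/16$ for large $J$.

The probability that at least $k/2$ of the $k$ independent words are supported is therefore at most $2^k16^{-k/2}=2^{-k}$. ∎

## 6. Proof of Theorem 1

**Proposition 8 (the gadget).** *There is an absolute constant $\varepsilon\in(0,1)$ with the following property. Let $J$ be sufficiently large, let $|P|\le2^{J^3}$, and let $g\ge2^J$ be an integer. Put $\delta=2^{-\eta J}$. Then there is a weighted stacked triangulation, with integer total weight $W$, such that:*

1. *$g\le W\le2^{23J}g$, and at most $3W/g$ faces have positive weight;*
2. *there are at most $4\delta W$ inner vertices, each adjacent to an outer vertex;*
3. *in every feasible drawing on $P$, the outer triangle contains at least $(1+\varepsilon)W$ points of $P$.*

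*Proof.* Take $\theta,k,u,h$ as in Section 5. Take the constant $s$ and the weighted skeleton from Proposition 4. Subdivide every designated slot and weight its new faces as in Proposition 7.

The total weight is the number $W$ of Proposition 4, and $11uk\le W\le9suk$. Since $uk=J^82^{22J}g$, we have $W\le2^{23J}g$ for large $J$.

There are $11k^2K\le W/g$ steps in all. So at most $2W/g+8k\le3W/g$ faces have positive weight. The number of inner vertices is at most
$$(h+1)W/g+15k\le(h+2)W/g\le4\delta W.$$
The base of every designated slot contains $b$ or $c$, so every inner vertex is adjacent to $b$ or $c$.

By Proposition 7, a feasible drawing yields a feasible drawing of the skeleton in which every designated slot satisfies (2). Proposition 4 then gives property 3, with $\varepsilon=\theta/(18s)$. ∎

Now let $n$ be large, and let $P$ be universal for the class in (a) or (b). We may assume $|P|\le n^2$. Put $J=\lfloor\sqrt{\log n}/6\rfloor$, so that $|P|\le2^{J^3}$.

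**Nesting the gadgets.** We construct stacked triangulations $G_0,\dots,G_J$ and integers $M_i$ such that every proper drawing of $G_i$ on $P$ has at least $M_i$ points of $P$ inside its outer triangle. Let $N_i$ be one plus the number of inner vertices of $G_i$, and put $\rho_i=N_i/M_i$. We maintain $\rho_i\le2$.

Start with $G_0=K_4$ and $M_0=1$, so $\rho_0=2$. Given $G_i$, take the gadget of Proposition 8 with $g=2^JM_i$. In each face of weight $w>0$, do the following with $r=\lceil w/M_i\rceil$:

- insert $r$ vertices successively, all adjacent to one fixed corner of the face;
- paste a copy of $G_i$ into each of $r$ of the resulting faces, identifying its outer triangle with the boundary of the face.

This adds $rN_i$ vertices to the face. Call the resulting stacked triangulation $G_{i+1}$.

A proper drawing of $G_{i+1}$ draws every copy of $G_i$ properly, so it restricts to a feasible drawing of the gadget. We may therefore take
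$$M_{i+1}=\lceil(1+\varepsilon)W\rceil\le2^{25J}M_i.$$
Counting vertices, and using $\rho_i\le2$ and $1/W\le2^{-J}\le\delta$, we get
$$N_{i+1}\le1+4\delta W+N_i\Big(\frac W{M_i}+\frac{3W}g\Big)\le(\rho_i+11\delta)W.$$
Hence
$$\rho_{i+1}\le\frac{\rho_i+11\delta}{1+\varepsilon},$$
which is at most 2 for large $J$. Solving the recurrence gives, for $0\le i\le J$,
$$\rho_i\le2(1+\varepsilon)^{-i}+\frac{11}{\varepsilon}\,2^{-\eta J}\le C\,2^{-\beta i},\tag{7}$$
where $C,\beta>0$ are absolute constants. Also $N_i\le2M_i\le2\cdot2^{25J^2}\le2n^{25/36}$. By induction, every vertex of $G_i$ is within graph distance $2i+1$ of the outer triangle.

**The final graph.** Fix $i\le J$, and let $r=\lfloor(n-3)/N_i\rfloor$. Take a fan with $n-3-r(N_i-1)\ge r$ inner vertices, and paste copies of $G_i$ into $r$ of its inner faces. The result $G$ is a planar 3-tree with exactly $n$ vertices. Every vertex is within distance $2i+2$ of the outer triangle, so $G$ is $(2i+3)$-outerplanar.

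Consider any drawing of $G$ on $P$, proper or not. Its unbounded face is an inner face of at most one copy of $G_i$. The other copies are drawn properly, in disjoint triangles. So if $G$ can be drawn on $P$, then by (7),
$$|P|\ge(r-1)M_i=\frac{(r-1)N_i}{\rho_i}\ge\frac{n}{2C}\,2^{\beta i}.$$

Taking $i=J$ proves (a). Taking $i=\min\{J,\lfloor(d-3)/2\rfloor\}$ proves (b). In both cases $\alpha$ is a sufficiently small absolute constant. ∎

## 7. Concluding remarks

We have not optimized $\alpha$, and the value given by the proof is very small. Gordon's construction [10] gives $\log(f(n)/n)\le(\sqrt2+o(1))\sqrt{\log n}$, and the optimal constant remains open. Our graphs have vertices of large degree, so the proof does not decide whether planar graphs of each fixed maximum degree have universal point sets of linear size.
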